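# Reconstruction of a bordered Riemann surface and of its measurable conductivity from one boundary arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reconstruct a bordered surface of unknown topology, its complex structure and its bounded measurable conductivity from the Dirichlet-to-Neumann operator on an arbitrary boundary arc. The scattering data are discrete and have no exceptional values, and finite linear systems take the place of the $\bar\partial$-equation. For Hölder conductivities the method gives logarithmic stability, in every genus and from every arc.

## 0. Introduction

### 0.1. Inverse conductivity problem

Let $X$ be a compact connected oriented smooth surface with boundary $bX$. A conductivity is a measurable field $\hat\sigma$ of endomorphisms of $T^*X$ such that the form $a\wedge\hat\sigma b$ is symmetric, bounded and uniformly positive. Fix an open arc $\Gamma\subset bX$ with distinct end points. For $f\in H^{1/2}_{00}(\Gamma)$, extended by zero, let $u_f\in H^1(X)$ solve $d(\hat\sigma du_f)=0$, $u_f|_{bX}=f$. The data are
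$$\langle\Lambda_\Gamma f,g\rangle=\mathcal E(u_f,u_g),\qquad \mathcal E(u,u')=\int du\wedge\hat\sigma\,du'.$$
By the measurable Riemann mapping theorem, $\hat\sigma d=\sigma d^c$ for a unique complex structure with quasiconformal charts and a scalar $\sigma$ with $\log\sigma\in L^\infty$. Here $d^c=i(\bar\partial-\partial)$. The problem is to compute this Riemann surface and $\sigma$ from $\Lambda_\Gamma$.

For plane domains and data on the whole boundary, reconstruction is due to Novikov [N] and Nachman [Na]. Uniqueness in $L^\infty$ was proved in [AP], [ALP], and logarithmic stability for Hölder conductivities in [BFR]. Harrach [Ha] recently proved uniqueness in $L^\infty$ from local data on plane domains. For simply connected domains he also constructs the full data from the local data.

On surfaces, constant $\sigma$ was treated in [LU], [Be], [HM1]. Henkin and Michel [HM2] gave a reconstruction scheme for $\sigma\in C^3$ on a known Riemann surface. It was corrected and extended by Henkin and Novikov [HN], and unknown complex structures were studied in [HS], [Mi]. These schemes use the whole boundary and several derivatives of $\sigma$. Uniqueness theorems for potentials on smooth surfaces are in [GT], [CLT], [CFKU], and a log-log estimate from full data is in [AT].

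### 0.2. Main results

Glue the upper side of the rectangle $W=[-2,2]\times[0,1]$, with coordinate $\zeta$ and conductivity $1$, to $\bar\Gamma$. This gives a bordered Riemann surface $Y=X\cup W$. Put $I=(-1,1)\times\{0\}$ and $H=H^{1/2}_{00}(I)$. The Dirichlet-to-Neumann operator $\Lambda:H\to H^*$ of $Y$ is known, because
$$\langle\Lambda f,f\rangle=\min\Big\{\int_W|\nabla u|^2+\langle\Lambda_\Gamma u|_\Gamma,u|_\Gamma\rangle:\ u\in H^1(W),\ u=f\text{ on }bW\setminus\Gamma\Big\}.\tag{0.1}$$
Its kernel $\Lambda(s,t)$ is real analytic for $s\neq t$. Let $\hat Y$ be the double of $Y$. Let $\pi:\mathbb H\to\operatorname{int}Y$ be a universal covering by the upper half-plane, chosen so that a lift $\tilde I$ of $I$ contains $[0,\infty]$.

**Theorem 1.** *For every $X$, $\hat\sigma$ and $\Gamma$ as above, the Riemann surface $X$, the position of $\Gamma$ on its boundary and the function $\sigma$ are obtained from $\Lambda_\Gamma$ as follows.*

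**I.** *For $p\ne q$ in $I$, let $g_n(s)$ be a nontrivial real combination of the functions $\partial_t^k\Lambda(s,p)$, $0\le k<n$, which vanishes at $q$ to order at least $n-1$. For $s,s'\in I\setminus\{p,q\}$,*
$$\lim_{r\to0}\lim_{n\to\infty}\frac1n\log\frac{\max_{|t-s|\le r}|g_n(t)|}{\max_{|t-s'|\le r}|g_n(t)|}=\varphi_{pq}(s)-\varphi_{pq}(s'),\tag{0.2}$$
*where $\varphi_{pq}$ is harmonic on $\hat Y$ except for the singularities $\log|\zeta-q|$ and $-\log|\zeta-p|$. These functions give an algebraic equation of $\hat Y$, and then $Y$ and $X$ (§2).*

**II$_a$.** *The Dirichlet-to-Neumann operator $\tilde\Lambda$ of $(\mathbb H,\sigma\circ\pi)$ on $\tilde I$ is obtained as the limit of the solutions of the linear least squares problems (3.1).*

**II$_b$.** *For every $(a,b)\in\mathbb Z^2$ there is a unique Faddeev type function $\psi_{a,b}$ for $\sigma\circ\pi$, with the zeros and poles of $(z-1)^a(-z)^b$ (§4). These functions satisfy*
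$$\psi_{a+1,b}+\psi_{a,b+1}+\beta_{a,b}\psi_{a,b}=0.\tag{0.3}$$
*The scattering data $\beta_{a,b}>0$ are computed from $\tilde\Lambda$ by finite linear algebra.*

**II$_c$.** *Let $z\in\mathbb H$, and choose $\xi_0\in\mathbb C$ so that none of the numbers $\operatorname{Re}\big(\xi_0(z-1)^a(-z)^b\big)$ is zero. Let $T_N$ be the lattice triangle $a,b\ge-N$, $a+b\le N$. Exactly $3N$ boundary edges of $T_N$ have ends where these numbers are of the same sign. Delete one such edge, and call the set of the others $S$. For large $N$ the system*
$$w_{a+1,b}+w_{a,b+1}+\beta_{a,b}w_{a,b}=0\ \text{ in }T_N,\qquad w_m=w_{m'}\ \text{ for }\{m,m'\}\in S,\tag{0.4}$$
*has a unique solution with $w_{0,0}=1$, $w_{1,0}=i$. As $N\to\infty$, $w_{2,0}$ tends to a limit $A(z)+iB(z)$, with $A,B$ real. Almost everywhere in $\mathbb H$,*
$$\sigma\circ\pi=\frac{\operatorname{Im}Z}{u},\qquad\text{where}\quad Z=-\frac{A_{\bar z}}{B_{\bar z}},\quad d\log u=\frac{d^c\operatorname{Re}Z}{\operatorname{Im}Z},\quad u=\operatorname{Im}Z\text{ near }\tilde I.\tag{0.5}$$

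**Theorem 2.** *Let $X$ be a compact connected bordered Riemann surface, $\Gamma\subset bX$ an arc, $0<\alpha<1$ and $M>0$. There are $C,c>0$ such that, if $\|\log\sigma_j\|_{C^\alpha(X)}\le M$ for $j=1,2$ and $\|\Lambda_\Gamma^1-\Lambda_\Gamma^2\|\le\varepsilon<1/2$, then*
$$\|\sigma_1-\sigma_2\|_{L^\infty(X)}\le C|\log\varepsilon|^{-c}.$$

*Remarks.* By Mandache [Ma], a power of the logarithm is the best possible modulus, even for full data on a disc. We do not optimize $c$, and we claim no rate in Theorem 1 when $\sigma$ is only measurable.

The order of the steps in II is that of [N] and [HM2]. Subexponential asymptotics and the argument principle in the spectral parameter come from [AP]. For functions without zeros, Lemma 1.1 and its proof are those of [Ha, Lemma 4], and our $\psi_{a,b}$ are close to the Bernstein type solutions of [Ha]. Equation (0.3) is the linear problem of the discrete KP equation. The map $\hat w$ in §5 is modelled on the t-holomorphic functions of [CLR].

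## §1. Exponential growth of solutions. Weighted maximum principle

Call $\psi=v+iu\in H^1_{loc}$ *$\sigma$-holomorphic* if $d^cv=\sigma\,du$. Equivalent equations are
$$v_{\bar z}+i\sigma u_{\bar z}=0,\qquad\psi_{\bar z}=\mu\overline{\psi_z},\quad\mu=\frac{\sigma-1}{\sigma+1}.\tag{1.1}$$
Such functions are quasiregular. Every solution of $d(\sigma d^cu)=0$ is locally the imaginary part of one. A solution vanishing on a boundary arc extends by odd reflection, $\sigma$ being extended evenly.

We use the following standard facts.

- A quasiregular map is a holomorphic function of a quasiconformal one. Normalized $K$-quasiconformal maps form a compact family, uniformly Hölder together with their inverses and bounded in $W^{1,p}_{loc}$ for some $p>2$ [AIM].
- Solutions satisfy unique continuation and a three circles inequality [ARRV].
- For quasiregular $\psi$, $\log|\psi|$ is a subsolution of a uniformly elliptic divergence equation. For a nonnegative supersolution $y$ on the disc $D(x,4r)$, the $L^{3/2}$-means of $y$ and $r|\nabla y|$ on $D(x,r)$ are at most $C\inf_{D(x,r)}y$ (weak Harnack inequality) [HKM].

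A *weight* is a harmonic function $\varphi\in C^\infty(Y)$ whose normal derivative has compact support in $I$. From now on $u_f$ denotes the solution on $Y$. Put
$$\|f\|_{\varphi}^2=\|e^{-\varphi}f\|_H^2+\|e^{-\varphi}\Lambda f\|_{H^*}^2.$$

**Proposition 1.1.** *For every weight $\varphi$ and compact $K\subset Y$,*
$$\|u_f\|_{H^1(K)}\le Ce^{\tau(1+\max_K\varphi)}\|f\|_{\tau\varphi},\qquad f\in H,\ \tau\ge0.$$
*The constant is uniform when $\log\sigma$ ranges over a set which is bounded in $L^\infty$ and compact in $L^1$.*

In the next two lemmas $\tau_j\to\infty$, and the functions $\log\sigma_j$ are uniformly bounded and converge almost everywhere.

**Lemma 1.1.** *Let $\psi_j\not\equiv0$ be $\sigma_j$-holomorphic, with $\tau_j^{-1}d\psi_j/\psi_j$ bounded in $L^{3/2}_{loc}$. Then $\tau_j^{-1}\bar\partial\psi_j/\psi_j\to0$ weakly, and every $L^1_{loc}$ limit of $\tau_j^{-1}\log|\psi_j|$ is subharmonic.*

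*Proof.* Drop the index and put $E=\bar\psi/\psi$. The zeros of $\psi$ are isolated, so $E\in W^{1,3/2}_{loc}$. By (1.1),
$$\frac{\bar\partial\psi}{\psi}=\frac{\mu\,\bar\partial E}{1-\mu E}=\sum_{m\ge1}\mu^m\,\frac{\bar\partial (E^m)}m.\tag{1.2}$$
The forms $\bar\partial(E^m)/(m\tau_j)$ are bounded in $L^{3/2}_{loc}$ uniformly in $m,j$. They tend weakly to zero because $|E|=1$. Since $\mu_j$ converges almost everywhere and $\sup_j\|\mu_j\|_\infty<1$, the first assertion follows. The second follows from
$$\Delta\log|\psi|=2\pi\sum_{\psi(x)=0}m_x\delta_x+4\operatorname{Re}\,\partial_z(\psi_{\bar z}/\psi),$$
where $m_x>0$ are the local degrees. ∎

The *indicator* of a sequence of $\sigma_j$-solutions $u_j$ is the upper semicontinuous function
$$\Phi(x)=\lim_{r\to0}\limsup_{j}\tau_j^{-1}\log\|u_j\|_{H^1(D(x,r))}.$$
At interior points the supremum norm gives the same value.

**Lemma 1.2.** *Suppose that $\Phi<+\infty$ on a plane domain.*

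i) *$\Phi$ is subharmonic or identically $-\infty$.*

ii) *Suppose that near a real point $x$ the $u_j$ are harmonic and vanish on $\mathbb R$, and that their normal derivatives are $O(e^{t\tau_j})$ in $H^{-1/2}$. Then $\Phi(x)\le t$.*

*Proof.* i) Otherwise a smooth $q$ with $\Delta q<0$ touches $\Phi$ from above at some point $x_0$.

We may assume $dq(x_0)\ne0$. Indeed, if $dq(x_0)=0$, take a nondegenerate quadratic form $q_0$ with $\Delta q_0<0$ such that $\Phi(x)-q_0(x-x_0)$ has a strict maximum at $x_0$ on a closed disc. For $y$ near $x_0$, maximize $\Phi(x)-q_0(x-y)$ on this disc. A maximum point $x\ne y$ gives the desired contact. If there is never such a point, then $\Phi(x)-\Phi(y)\le q_0(x-y)$ for all $x,y$ near $x_0$. This forces $q_0\ge0$, which is impossible.

Choose $x_1$ near $x_0$ with $q(x_1)<q(x_0)$, so that every $x$ close enough to $x_0$ is joined to $x_1$ by a path on which $\Phi\le q\le q(x)$. Let $\psi_j=v_j+iu_j$ be $\sigma_j$-holomorphic with $v_j(x_1)=0$, and put $\rho_j=\tau_j^{-1}\log|\psi_j|$. The oscillation of $v_j$ on a disc is bounded by $C\sup|u_j|$ on the double disc. Hence $\rho_j\le q+o(1)$ uniformly near $x_0$. Along a subsequence, $\rho_j(y_j)\to q(x_0)$ for some points $y_j\to x_0$.

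Apply the weak Harnack inequality to $r+\max_{D(x_0,4r)}q-\rho_j$. It shows that $\rho_j$ is bounded in $W^{1,3/2}$ near $x_0$, and that a limit $\rho$ has mean $q(x_0)+O(r)$ on $D(x_0,r)$. Quasiregularity gives $|d\psi_j/\psi_j|\le C\tau_j|d\rho_j|$, so $\rho$ is subharmonic by Lemma 1.1. But $\rho\le q$ and $\rho(x_0)=q(x_0)$, which contradicts $\Delta q<0$.

ii) The normal derivative extends holomorphically, and a second primitive of it is $O(e^{t\tau_j})$ on a real interval about $x$. Apply the two constants theorem to this primitive, and then Cauchy's inequalities. ∎

*Proof of Proposition 1.1.* If the estimate fails, there are $\tau_j\to\infty$, $\sigma_j$ as above and $f_j$ with $\|f_j\|_{\tau_j\varphi}=1$ such that the indicator of $u_{f_j}$ satisfies $0<m=\max_Y(\Phi-\varphi)<\infty$. Let $F$ be the closed set where this maximum is attained. By Lemma 1.2, $F$ contains a neighbourhood of each of its points lying in $\operatorname{int}Y$.

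Let $x\in F\cap bY$ and $t=\varphi(x)+m/2$. Take a cutoff $\vartheta$, equal to $1$ near $x$ and supported in $\{\varphi<t\}$. Then $u_{\vartheta f_j}=O(e^{t\tau_j})$ in $H^1(Y)$, and $u_{f_j}-u_{\vartheta f_j}$ extends near $x$ by reflection. The indicator $\Phi'$ of these extensions is even and subharmonic, and $\max(\Phi',t)=\max(\Phi,t)$.

If $x\in I$, Lemma 1.2 ii) gives $\Phi'(x)\le t$, a contradiction. If $x\notin I$, the even extension of $\varphi$ is harmonic near $x$, so $F$ contains a neighbourhood of $x$. Thus $F$ is open, closed, nonempty and disjoint from $I$, which is impossible. ∎

## §2. Reconstruction of the Riemann surface

**Proposition 2.1.** *Formula (0.2) holds. Fix distinct $q,p_0,p_1\in I$, and put on $I$*
$$z_1=\varphi'_{p_1q}/\varphi'_{p_0q},\qquad z_2=\varphi'_{pq}/\varphi'_{p_0q}.$$
*These functions satisfy an irreducible real polynomial equation $P(z_1,z_2)=0$. For all but finitely many $p$ the degree of $P$ in $z_2$ is maximal, and then $\hat Y$ is the normalization of the projective curve $P=0$.*

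*Proof.* The function $g_n$ is the normal derivative of the corresponding combination $u_n\not\equiv0$ of derivatives of the Poisson kernel at $p$. Extend $u_n$ oddly to $\hat Y\setminus\{p\}$. Normalize it by $\sup|u_n|=1$ outside a small disc $D$ about $p$.

The form $\partial u_n$ has a pole of order at most $n+1$ at $p$ and a zero of order at least $n-1$ at $q$. By Schwarz's lemma, the indicator $\Phi$ of any subsequence, with $\tau_n=n$, satisfies $\Phi\le\varphi_{pq}+C$. By Lemma 1.2, $\Phi-\varphi_{pq}$ extends subharmonically to $\hat Y$, so it is constant. The normalization gives
$$\Phi=\varphi_{pq}-\max_{\hat Y\setminus D}\varphi_{pq}$$
for every subsequence.

Let $J\subset I\setminus\{p,q\}$ be a compact interval. Clearly $\limsup n^{-1}\log\max_J|g_n|\le\max_J\Phi$. Lemma 1.2 ii) excludes a smaller limit along a subsequence. This proves (0.2).

The function $\varphi_{pq}$ is even, so $\varphi'_{pq}\,ds$ is the restriction of the meromorphic form $2\partial\varphi_{pq}$, which has simple poles at $p$ and $q$. Thus $z_1,z_2$ are meromorphic on $\hat Y$ and real on $I$, and $z_1$ is not constant.

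The function $z_2$ has a pole at $p\ne p_0$, and its other poles are zeros of $\partial\varphi_{p_0q}$. For all but finitely many $p$, the fibre of $z_1$ through $p$ contains none of these zeros, and $dz_1(p)\ne0$. The map from $\hat Y$ to the normalized curve then has degree one. In general this degree equals $\deg z_1/\deg_{z_2}P$, which proves the last assertion. ∎

The coefficients of $P$ solve linear equations. Complex conjugation induces the involution of $\hat Y$, and $Y$ is the half adjacent to $I$ on the side $\operatorname{Im}\zeta>0$. Analytic continuation of $(z_1,z_2)$ from $I$ to the rectangle locates $W$, hence $X$ and $\Gamma$. Part I is proved. The covering $\pi$ and the weights depend only on the Riemann surface $Y$, so they are now known.

## §3. Dirichlet-to-Neumann data of the universal covering

If $Y$ is a disc, then $\tilde\Lambda=\Lambda$. Otherwise choose disjoint bands $[0,1]\times[-3,3]\subset Y$ whose complement is connected and simply connected. Each band is to meet $bY$ exactly in its ends $\{0,1\}\times[-3,3]$, with at least one end in $I$. Let $\mathcal B(J)$ be the union of the sets $[0,1]\times J$, and put
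$$U^\pm=Y\setminus\mathcal B(\pm[1,3]),\qquad F^\pm=\mathcal B(\pm[3/2,5/2]).$$
Then $Y=U^+\cup U^-$, and every component of $U^+\cap U^-$ contains an interval of $I$.

There are weights $\varphi^\pm$ with $\varphi^\pm\ge2$ on $F^\pm$ and $\varphi^\pm\le-2$ on $\overline{U^\pm}$. To see this, note that $I$ meets every component of the complement of the double of $F^\pm\cup\overline{U^\pm}$. By Runge's theorem on $\hat Y$ [R], the function equal to $3$ and $-3$ on the two parts is approximated by meromorphic functions with poles on $I$. The even part of the real part of an approximant solves a Neumann problem with datum supported at the poles. Mollifying this datum gives $\varphi^\pm$.

For $\rho\in H^*$ and $\varphi=\varphi^\pm$, the data determine the Hilbert norm
$$d_\tau^\pm(\rho)^2=\min_{g\in H}\big(\|e^{-\tau\varphi}g\|_H^2+\|e^{-\tau\varphi}(\Lambda g-\rho)\|_{H^*}^2\big).$$

Let $\tilde Y$ be the universal covering of the bordered surface $Y$. A *sheet* $Q$ of sign $\pm$ is a component of the preimage of $Y\setminus\mathcal B(\{\pm2\})$; it projects homeomorphically. Fix cutoffs $\vartheta^\pm$, equal to $1$ outside $F^\pm$ and to $0$ near $\mathcal B(\{\pm2\})$.

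Let $r\in\ell^2(H^*)$ be a family of currents, one on each lift of $I$. Denote by $r_Q\in H^*$ the projection of $r|_Q$, multiplied by $\vartheta^\pm$. For $f\in H$, placed on $\tilde I$ and extended by zero, define $f_Q$ in the same way. With the sign of $Q$ understood, put
$$J_T(r)=\sum_Q\sum_{\tau=0}^Td_\tau(r_Q-\Lambda f_Q)^2.\tag{3.1}$$
This quadratic functional is continuous. The terms with $\tau=0$ make it coercive, uniformly in $T$.

**Proposition 3.1.** *As $T\to\infty$, the minimizers of $J_T$ converge weakly. The component of the limit on $\tilde I$ is $\tilde\Lambda f$.*

*Proof.* Poincaré's inequality holds in $H^1_0(\tilde Y)$, sheet by sheet. So there is a unique solution $\tilde u\in H^1(\tilde Y)$ with boundary value $f$. By conformal invariance of the energy, it solves the Dirichlet problem in $\mathbb H$. Let $r^*$ be its family of currents. By weak lower semicontinuity, it suffices to show that $r^*$ is the only $r$ with $J_\infty(r)<\infty$.

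The annihilator of the graph of $\Lambda$ consists of the pairs $(-\Lambda g,g)$. Therefore
$$d_\tau(\rho)=\sup_{g\ne0}|\langle\rho,g\rangle|/\|g\|_{-\tau\varphi}.$$
If $h$ is the projection of $\tilde u|_Q$, then
$$\langle r^*_Q-\Lambda f_Q,g\rangle=\mathcal E(h,\vartheta u_g)-\mathcal E(\vartheta h,u_g)=\int\sigma\,d\vartheta\wedge(u_g\,d^ch-h\,d^cu_g).$$
The integrand is supported in $F^\pm$. Proposition 1.1 for the weight $-\varphi$ gives
$$d_\tau(r^*_Q-\Lambda f_Q)\le Ce^{-\tau}\|\tilde u\|_{H^1(Q)}.\tag{3.2}$$
Hence $J_\infty(r^*)<\infty$.

Now let $r$ be the difference of two families with finite $J_\infty$. Then $d_\tau(r_Q)\le a_Q$ for all $\tau$, with $\sum a_Q^2<\infty$. If $g_\tau$ realizes $d_\tau(r_Q)$, then $\|g_0\|_H\le a_Q$ and $\|g_{\tau+1}-g_\tau\|_{\tau\varphi}\le Ca_Q$. Proposition 1.1 and the definition of $d_\tau$ give
$$\|u_{g_{\tau+1}}-u_{g_\tau}\|_{H^1(U^\pm)}\le Ce^{-\tau}a_Q,\qquad(g_\tau,\Lambda g_\tau)=(0,r_Q)+O(e^{-\tau}a_Q)\ \text{ near }\overline{U^\pm}.\tag{3.3}$$
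So $u_{g_\tau}$ converges on $U^\pm$ to a solution $h_Q$ of norm $O(a_Q)$, which vanishes on $bY$ and has current $r_Q$ on $I\cap U^\pm$.

Lift $h_Q$ to $Q$. On each component of an overlap, two such lifts have the same Cauchy data on an interval, so they coincide. Together they define a solution in $H_0^1(\tilde Y)$, which must be zero. Thus $r=0$. ∎

## §4. Faddeev type functions. Existence, uniqueness and asymptotics

In §§4–5 we write $\sigma$ for the even extension of $\sigma\circ\pi$ to the sphere. It equals $1$ on a neighbourhood of $[0,\infty]$. Constants $C,c>0$ depend only on this neighbourhood and on $\|\log\sigma\|_\infty$. For $R\ge2$ put $K_R=\{|z|\le R,\ \operatorname{Im}z\ge1/R\}$. The constant implied in $O_R$ is at most $R^C$.

Let $\mathcal V$ be the real space of functions which are $\sigma$-holomorphic outside $\{0,1,\infty\}$, are meromorphic at these points, and satisfy $\psi(\bar z)=\overline{\psi(z)}$. Each $\psi\in\mathcal V$ is a real rational function of a quasiconformal map $\chi$ of the sphere. This $\chi$ commutes with conjugation, fixes $0,1,\infty$, and is conformal near $[0,\infty]$. In particular a nonzero $\psi$ has as many zeros as poles.

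Any real principal parts are realized by an element of $\mathcal V$, unique up to a real constant. Its imaginary part in $\mathbb H$ is a combination of derivatives of the Poisson kernel at $0,1,\infty$. Consequently $\psi'$ on $\tilde I$ is read from the kernel of $\tilde\Lambda$, and so are the Laurent series of $\psi$.

For $n=(a,b)\in\mathbb Z^2$ put $\psi_n^0=(z-1)^a(-z)^b$. Let $V_d(n)\subset\mathcal V$ consist of the functions whose orders at $1,0,\infty$ are at least $a$, $b$, $-a-b-d$.

We triangulate the plane by the *black* triangles $\Delta_n=(n,n+e_1,n+e_2)$, oriented in this order, and the *white* triangles $(m-e_1,m-e_2,m)$.

**Proposition 4.1.** *For $d\ge-1$, $\dim V_d(n)=d+1$. There is a unique $\psi_n\in V_0(n)$, the Faddeev type function, with $\psi_n/\psi_n^0\to1$ at infinity. Equation (0.3) holds with $\beta_n>0$. For every oriented edge $m\to m'$ of a black triangle,*
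$$\operatorname{Im}(\psi_{m'}/\psi_m)>0\quad\text{in }\mathbb H.\tag{4.1}$$

*Proof.* The dimension is $d+1$ when the three prescribed orders are nonpositive, and it is $0$ when $d=-1$. Raising one order lowers the dimension by at most one. This gives the dimension formula.

A nonzero element of $V_0(n)$ has exactly the prescribed orders and no other zeros. So $\psi_n$ exists and is unique, and $\psi_n/\psi_n^0>0$ on $\mathbb R\cup\{\infty\}$. The leading terms of $\psi_{n+e_1}$ and $\psi_{n+e_2}$ at infinity cancel, so their sum lies in $V_0(n)$. This gives (0.3), with
$$\beta_n=-\lim_{z\to1}\psi_{n+e_2}/\psi_n>0.$$

A nonzero element of $V_1(n)$ has at most one zero outside $\{0,1,\infty\}$, and by symmetry this zero is real. Hence $\psi_{m'}/\psi_m$ takes no real value in $\mathbb H$. Near its simple zero, this ratio is $z-1$, $-z/(z-1)$ or $-1/z$, multiplied by a holomorphic function positive on the real axis. This fixes the sign in (4.1). ∎

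The conditions defining $\psi_n$ are finitely many linear equations for its principal parts and its additive constant. Part II$_b$ is proved.

We have $\psi_n=\lambda_n\psi_n^0\circ\chi$, and compactness of the maps $\chi$ gives $|\log\lambda_n|\le C|n|$. Therefore
$$\log|\psi_n/\psi_n^0|=O(|n|)\ \text{ near }[0,\infty],\qquad\log|\psi_n|=O(|n|\log R)\ \text{ on }K_R.\tag{4.2}$$

More generally, a function $\psi\in V_3(n)$ without zeros in $\mathbb H$ has the form $(l\psi_n^0)\circ\chi$, where $l$ is a polynomial of degree at most $3$ with real zeros. Let $\omega(n)$ be the supremum, over all such $\psi$, of the uniform spherical distance from $\chi$ to the identity. Put
$$\eta_N=N^{-1}\max_{|n|\le4N}\big(1+|n|\,\omega(n)\big).$$

**Proposition 4.2.** *We have $\eta_N\to0$. For $\psi$ as above, $|n|\le4N$ and $z,z'\in K_R$,*
$$\log\frac{\psi(z')}{\psi(z)}=\log\frac{\psi^0_n(z')}{\psi_n^0(z)}+O_R(N\eta_N),\qquad\arg\frac{\psi_n(z)}{\psi_n^0(z)}=O_R(N\eta_N).\tag{4.3}$$
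*The logarithms vanish for $z'=z$, and the argument vanishes on $\mathbb R$.*

*Proof.* The estimates follow from the factorization. It remains to show that $\omega(n)\to0$. Take a sequence with $|n|\to\infty$, $n/|n|\to(a_0,b_0)$ and $\chi\to\chi_0$. The forms $|n|^{-1}d\psi/\psi$ are bounded in $L^2_{loc}(\mathbb H)$. They tend weakly to $d(G\circ\chi_0)$, where $G=a_0\log(z-1)+b_0\log z$. By Lemma 1.1, $G\circ\chi_0$ is holomorphic. So $\chi_0$ is a conformal automorphism of $\mathbb H$ fixing $0,1,\infty$, that is, the identity. ∎

## §5. Reconstruction of $\sigma$ from the scattering data

Note that $\psi_{0,0}=1$. By (4.1) there are unique real functions $A,B$ on $\mathbb H$ such that
$$\psi_{2,0}=A+B\psi_{1,0}.\tag{5.1}$$

**Proposition 5.1.** *For large $N$ the system in II$_c$ has a unique solution, and $w_{2,0}=A(z)+iB(z)+O(\eta_N^c)$.*

Fix $z\in K_R$. For a real linear functional $w$ on $\mathcal V$, write $w_n=w(\psi_n)$. Every real solution of the three-term equation in $T_N$ arises in this way. Indeed, such a solution is determined by its $3N+1$ values on the bottom row, and the corresponding $\psi_n$ are independent.

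By (4.1) there is a unique $\hat w(n)\in\mathbb C$ such that
$$w(\psi)=\operatorname{Re}\big(\hat w(n)\psi(z)\big)\quad\text{for all }\psi\in V_1(n).$$
Extend $\hat w$ to $\mathbb R^2$, affinely on each triangle. On the white triangle $(m-e_1,m-e_2,m)$ we have
$$\operatorname{Re}\big(\hat w\,\psi_m(z)\big)\equiv w_m.\tag{5.2}$$

**Lemma 5.1** (Argument principle). *Let $\Omega\subset\mathbb R^2$ be bounded and open, with $\hat w\ne0$ on $b\Omega$. Then $\deg(\hat w,\Omega,0)\ge0$. The degree is at least $1$ if $\hat w$ has a zero in $\Omega$. It is at least $2$ if $\hat w$ has two zeros in $\Omega$ at distance at least $10$.*

*The same holds for $\delta=\log\hat w-\log\hat y$, where $y$ is another functional and both logarithms are continuous on $\bar\Omega$.*

*Proof.* By (5.2) the Jacobian vanishes on white triangles. On $\Delta_n$, (5.2) gives
$$\hat w(n+e_j)-\hat w(n)=is_j/\psi_{n+e_j},\qquad s_1\operatorname{Im}\frac{\psi_m}{\psi_{n+e_1}}=s_2\operatorname{Im}\frac{\psi_m}{\psi_{n+e_2}},$$
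where $s_j\in\mathbb R$, $m=n+e_1+e_2$, and all functions are evaluated at $z$. By (4.1), either $s_1=s_2=0$ or $s_1s_2<0$. The Jacobian has the sign of $s_1s_2\operatorname{Im}(\psi_{n+e_1}/\psi_{n+e_2})$. So it is positive unless $\hat w$ is constant on $\Delta_n$. Hence the degree is nonnegative.

A zero in a white triangle is joined to an edge by a segment of zeros. We may therefore assume that the given zeros lie in closed black triangles. The restriction of $\hat w$ to $\Delta_n$ is equivalent to the restriction of $w$ to $V_2(n)$. These restrictions form a three-dimensional space containing the constants. So a small change of $w$ on $V_2(n)$ creates a nearby zero inside $\Delta_n$ with positive Jacobian.

For two zeros at distance at least $10$, the corresponding $n,n'$ differ by at least $3$ in one coordinate. Then $V_2(n)\cap V_2(n')=0$, and the two changes can be made independently. This gives the lower bounds.

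For $\delta$, apply the result to $\hat w-\hat y$ on $\Omega\cap\{|\delta|<1\}$. There $\hat w-\hat y$ is the product of $\delta$ and a function with a continuous logarithm. ∎

**Lemma 5.2.** *Let $y(\psi)=\operatorname{Re}(\xi\psi(z'))$, with $\xi\ne0$ and $z'\in\mathbb H$. Then $\hat y$ has no zeros. For $z'\in K_{2R}$ and $|k|\le3N$,*
$$\log\hat y(k)=\log\xi+(z'-z)\kappa(k)+O_R\big(N\eta_N+N|z'-z|^2\big),\tag{5.3}$$
*where $\kappa(k)=k_1/(z-1)+k_2/z$ is an orientation preserving isomorphism $\mathbb R^2\to\mathbb C$.*

*Proof.* Consider the white triangle in (5.2). If $y_m\ne0$, then $\hat y$ has no zero on it. If $y_m=0$, write $\xi\psi_m(z')=is$ and $\hat y(n)\psi_m(z)=is_n$ at the three vertices $n$. Let $m'$ follow $m$ in $\Delta_n$. Computing $y_{m'}$ in two ways and using (4.1), we see that $s_n$ has the sign of $s\neq 0$. So again there is no zero.

When $z'=z$ we have $\hat y\equiv\xi$. By homotopy the degree on every black triangle is zero, and Lemma 5.1 excludes zeros there.

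For $\lambda\in\mathbb C$, let $\psi^{n,\lambda}\in V_1(n)$ take the value $\lambda$ at $z$. Define $\psi^{k,\lambda}\in V_3(\lfloor k\rfloor)$ by affine interpolation in $k$. Then
$$\operatorname{Re}(\lambda\hat y(k))=\operatorname{Re}(\xi\psi^{k,\lambda}(z')).$$
The real linear map $\xi\mapsto\hat y(k)$ is invertible, and hence so is its transpose $\lambda\mapsto\psi^{k,\lambda}(z')$. This holds for every $z'\in\mathbb H$, so (4.3) applies to $\psi^{k,\lambda}$ when $\lambda\ne0$.

The modulus $|\hat y(k)/\xi|$ lies between the extreme values of $|\psi^{k,\lambda}(z')/\lambda|$. For the argument, choose $\lambda=\lambda(z')$ with $\xi\psi^{k,\lambda}(z')=1$. Then $\lambda\hat y(k)$ has real part $1$ and equals $1$ at $z'=z$, so its argument stays in $(-\pi/2,\pi/2)$. Now (4.3) and Taylor's formula give (5.3). ∎

Let $T'\subset\mathbb R^2$ be the triangle $k_1,k_2\ge-N$, $k_1+k_2\le N-1$.

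**Lemma 5.3.** *Let $m\ge10$, $N\ge30m$ and $\eta_N\le\eta\le R^{-C}$, with $C$ large. Suppose that on $bT'$ the map $\hat w$ has no zeros and has a continuous argument of oscillation at most $N\eta$. Then*
$$\big|w_n-\operatorname{Re}\big(\hat w(0)\psi_n(z)\big)\big|\le R^{C(m)}\eta^c|\hat w(0)|,\qquad n\in T_m.\tag{5.4}$$

*Proof.* By Lemma 5.1, $\hat w$ has no zeros in $T'$. The same lemma, with constant $\hat y$, shows that $\arg\hat w$ has oscillation at most $N\eta$ on all of $T'$.

*Step 1. The oscillation of $\log|\hat w|$ on $D=\{|k|\le N/10\}$ is $O_R(N\eta)$.*

For $k_0\in D$, consider the component through $k_0$ of the set $\big|\log|\hat w/\hat w(k_0)|\big|<1$. It is not relatively compact in the interior of $T'$. Otherwise $\log(\hat w/\hat w(k_0))$ would omit the imaginary axis on its boundary and have degree zero, contrary to Lemma 5.1. So this component contains a polygonal path from $k_0$ to the circle $|k|=N/2$.

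Suppose that the oscillation is at least $7L$, with $L>2$. Take eight such paths, at levels spaced by $L$. Two of their end points subtend an angle at most $\pi/4$ at the origin. For a suitable unit vector $\nu$, both of these paths cross the strip $N/10\le k\cdot\nu\le3N/10$. Two crossing subarcs, together with two segments on the sides of the strip, bound a Jordan quadrilateral in $T'$.

Choose $h\in\mathbb C$ with $\operatorname{Im}(h\kappa(k))=C_1\eta\,k\cdot\nu$ for all $k$. Take $y$ as in Lemma 5.2, with $z'=z\pm h$. Let $\log|\xi|$ be the mean of the two levels. With a suitable choice of $\arg\xi$, the function $\delta=\log\hat w-\log\hat y$ satisfies
$$\operatorname{Im}\delta=\mp C_1\eta\,(k\cdot\nu-N/5)+O_R(N\eta),\qquad\operatorname{Re}\delta=\log|\hat w/\xi|+O_R(C_1N\eta).$$
Let $C_1$ be a large power of $R$. Then $\operatorname{Im}\delta$ has opposite signs on the two straight sides. If $L>R^CN\eta$, then $\operatorname{Re}\delta$ has opposite signs on the other two sides. For one of the two choices of $z'$ the degree is $-1$, contrary to Lemma 5.1. This proves Step 1.

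*Step 2. Comparison with point evaluations.*

For $|z'-z|\le C_2\eta$, choose $\xi$ so that $\hat y(0)=\hat w(0)$. Put $\delta_{z'}=\log(\hat w/\hat y)$, with $\delta_{z'}(0)=0$. This function is continuous in $(z',k)$. By Step 1 and (5.3),
$$\delta_{z'}(k)=-(z'-z)\kappa(k)+O_R(N\eta)\quad\text{on }D.$$
Let $C_2$ be a power of $R$ so large that the first term dominates when $|z'-z|=C_2\eta$ and $k\in bD$. For $z'$ on this circle, $\delta_{z'}$ has degree $1$ on $D$. By Lemma 5.1 it has no zero in the annulus $10\le|k|\le N/10$.

The winding number of $z'\mapsto\delta_{z'}(k)$ on the circle is therefore the same for all $k$ in this annulus. It equals $1$ for $k\in bD$. Hence, for each $k$ in the annulus, there is $z'$ with $|z'-z|<C_2\eta$ such that $\hat w=\hat y$ both at $0$ and at $k$.

Take $k$ on the bottom row of $T_m$. Then $w(\psi)=\operatorname{Re}(\xi\psi(z'))$ for $\psi=1,\psi_{1,0},\psi_k$. By the factorization, these functions have Hölder norm at most $R^{C(m)}$ on $K_{2R}$, and $\operatorname{Im}\psi_{1,0}\ge R^{-C}$ there. The first two equalities give $\xi=\hat w(0)(1+O_R(\eta^c))$. The third then gives (5.4) at $k$. Equation (0.3) carries the estimate to the rest of $T_m$. ∎

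For a family of nonzero real numbers, or of signs, on lattice points, call an edge *even* if its ends carry the same sign.

**Lemma 5.4.** *Let $\psi'_n$ and $\eta_N'$ belong to a second conductivity of the same kind. Suppose that $w_n$ and $\operatorname{Re}(\xi\psi'_n(z))$ do not vanish on $bT_N$. Suppose also that their sets of even boundary edges coincide, or differ by moving one edge. Then on $bT'$ the map $\hat w$ has no zeros and has a continuous argument of oscillation $O_R(N\eta_N+N\eta_N')$.*

*Proof.* List the boundary points $m_j$ of $T_N$ counterclockwise. Each $m_j\to m_{j+1}$ is an oriented edge of a black triangle $\Delta_{n_j}$, and the points $n_j$ run through $bT'$. By (4.1) we can choose $\theta_j=\arg\psi_{m_j}(z)$ with $0<\theta_{j+1}-\theta_j<\pi$.

By (5.2), $\hat w\ne0$ on $[n_{j-1},n_j]$. Continuing its argument along $bT'$, we get integers $h_j$ such that
$$|\arg\hat w+\theta_j-\pi h_j|<\pi/2\quad\text{on }[n_{j-1},n_j].$$
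Comparison at $n_j$ shows that $h_{j+1}-h_j$ is $0$ if the edge $m_jm_{j+1}$ is even, and $1$ otherwise. The integers $h_j'$ defined by $|\arg\xi+\theta'_j-\pi h'_j|<\pi/2$ obey the same rule. So $h_j-h_j'$ is periodic, with oscillation at most $1$.

By (4.1), $\theta_j-\theta'_j$ has the same increments as the branches of $\arg(\psi_{m_j}/\psi'_{m_j})(z)$ which vanish on $\mathbb R$. Hence it is also periodic, and (4.3) bounds its oscillation. ∎

*Proof of Proposition 5.1.* Consider signs on $T_N$ such that no black triangle is monochrome. Each black triangle then has one even edge, and each white triangle has one or three. There are $3N$ more black triangles than white ones. Hence
$$\#\{\text{even boundary edges}\}+2\,\#\{\text{monochrome white triangles}\}=3N.\tag{5.5}$$

Let $\epsilon_n$ be the sign of $\operatorname{Re}(\xi_0\psi_n^0(z))$. On a triangle of either colour, the three numbers $\psi_n^0(z)$ have a vanishing combination with positive coefficients. So $\epsilon$ has no monochrome triangle, and it has exactly $3N$ even boundary edges.

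Let $\mathcal S$ be the space of real solutions of (0.4). Its dimension is at least $2$. For $w\in\mathcal S$, form two *completions* of $\operatorname{sign}w$ by using $\epsilon$, or $-\epsilon$, wherever $w_n=0$. Since $\beta_n>0$, neither completion has a monochrome black triangle. The edges of $S$ are even for both.

Choose a nonzero $w\in\mathcal S$ which also has equal values at the ends of the deleted edge. If $w$ vanished somewhere on $bT_N$, some boundary edge would have exactly one zero end. One of the completions would then have more than $3N$ even boundary edges, contrary to (5.5). So the elements of $\mathcal S$ without zeros on $bT_N$ are dense in $\mathcal S$.

By (5.5), the even boundary edges of such an element are those of $S$ and one more. Lemma 5.4, with $\psi'=\psi^0$, and Lemma 5.3 give (5.4) with $\eta=O_R(\eta_N)$. By continuity, (5.4) holds on all of $\mathcal S$.

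Along oriented edges of a fixed direction, the argument of $\psi_n^0(z)$ increases by a fixed angle in $(0,\pi)$. So we can choose $m=m(z)\ge10$ such that any $3m$ consecutive collinear edges include one which is even for $\epsilon$.

Suppose that $w\in\mathcal S$ and $w_{0,0}=w_{1,0}=0$. Then $\hat w(0)=0$, and $w=0$ on $T_m$ by (5.4). Let $\Delta$ be a maximal lattice triangle homothetic to $T_m$, with $T_m\subset\Delta\subset T_N$, on which $w=0$.

If $\Delta\ne T_N$, take an edge which is even for $\epsilon$ on a side of $\Delta$ not contained in $bT_N$. Then $w$ vanishes at the third vertex of the adjacent white triangle. Otherwise this triangle would be monochrome for one completion, and the left side of (5.5) would be at least $3N+1$. The three-term equation now gives $w=0$ on the whole adjacent row, contrary to maximality. Hence $w=0$.

Thus $w\mapsto(w_{0,0},w_{1,0})$ is an isomorphism $\mathcal S\to\mathbb R^2$. Finally, (5.1) and (5.4) give
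$$w_{2,0}=A(z)w_{0,0}+B(z)w_{1,0}+O_R(\eta_N^c)\big(|w_{0,0}|+|w_{1,0}|\big).\tag{5.6}$$
Apply this to the real and imaginary parts of the solution. ∎

**Proposition 5.2.** *The functions $A,B$ satisfy (0.5).*

*Proof.* Write $\psi_{1,0}=v+iu$, so that $u>0$ in $\mathbb H$. Then $A,B\in H^1_{loc}$ and $\psi_{2,0}=(A+Bv)+iBu$. Applying (1.1) to both functions gives
$$A_{\bar z}+(v+i\sigma u)B_{\bar z}=0.$$
Locally $v+i\sigma u$ stays in a compact subset of $\mathbb H$, so $A+iB$ or its conjugate is locally quasiregular. It is not constant, because $1,\psi_{1,0},\psi_{2,0}$ are independent. Hence $B_{\bar z}\ne0$ almost everywhere, and $Z=v+i\sigma u$. Now (0.5) follows from $d^cv=\sigma\,du$ and from $\sigma=1$ near $\tilde I$. ∎

Theorem 1 is proved.

## §6. Logarithmic stability

We work under the assumptions of Theorem 2, and we may assume that $\varepsilon$ is small. Constants depend only on $X,\Gamma,\alpha,M$. Glue $W$ by a real analytic parametrization of $\bar\Gamma$. The surface $Y$ is the same for both conductivities, and its charts at the corners are power maps. Each $\sigma_j$ is of class $C^\alpha$ on either side of $\Gamma$. By (0.1), $\|\Lambda^1-\Lambda^2\|\le C\varepsilon$.

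**Lemma 6.1.** $\|\tilde\Lambda^1-\tilde\Lambda^2\|\le C\varepsilon^c$.

*Proof.* Let $\|f\|_H=1$, and let $r$ be the difference of the two families of currents on $\tilde Y$. Take $T=\lfloor c|\log\varepsilon|\rfloor$ with $c$ small. For $\tau\le T$, the operators $e^{-\tau\varphi}(\Lambda^1-\Lambda^2)e^{\tau\varphi}$ and $e^{-\tau\varphi}(\Lambda^1-\Lambda^2)$ have norm at most $1$. So the norms $d_\tau$ of the two conductivities agree within a factor $2$. By (3.2), $d_\tau(r_Q)\le a_Q$ for $\tau\le T$, with $\sum a_Q^2\le C$.

Use (3.3) for $\sigma_1$ up to $\tau=T$, and subtract a solution of norm $O(e^{-T}a_Q)$ to remove the boundary values near $\overline{U^\pm}$. This gives solutions $h_Q$ of norm $O(a_Q)$ on $U^\pm$, vanishing on $bY\cap U^\pm$, with current $r_Q+O(\varepsilon^ca_Q)$.

By reflection, the two constants theorem and the three circles inequality, $h_Q-h_{Q'}=O(\varepsilon^c(a_Q+a_{Q'}))$ in $H^1$ on compact subsets of the overlaps. Patch the $h_Q$ with a partition of unity lifted from the cover $U^+,U^-$. The result $h\in H^1_0(\tilde Y)$ satisfies
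$$\mathcal E_1(h,g)=\langle r,g\rangle+O(\varepsilon^c)\|g\|_{H^1}$$
for all $g\in H^1(\tilde Y)$ with trace supported over $\bar I$. Taking $g=h$ gives $\|h\|_{H^1}\le C\varepsilon^c$. Then general $g$ gives $\|r\|\le C\varepsilon^c$. ∎

**Lemma 6.2.** $\eta_N\le CN^{-c}$.

*Proof.* The hyperbolic metric of $\operatorname{int}Y$ is comparable to $ds/\operatorname{dist}(\cdot,bY)$ and has positive injectivity radius. The set $K_R$ has hyperbolic diameter $O(\log R)$. So on $K_R$ we have $R^{-C}\le|d\pi|\le R^C$, and $\pi$ is injective on discs of radius $R^{-C}$.

Mollify $\mu$ on $Y$ at scale $h=|n|^{-1/2}$ and lift it. On $K_R$ the result satisfies $|\nabla\mu_h|\le R^C/h$ and $\|\mu-\mu_h\|_{L^1}\le R^Ch^\alpha$. For $\psi=(l\psi_n^0)\circ\chi$ as in §4, put
$$g=|n|^{-1}\big(\log\psi+\log(1-\mu_h\bar\psi/\psi)\big).$$
By (1.2),
$$|\bar\partial g|\le R^C\big(|\mu-\mu_h|\,|d\chi|+|n|^{-1/2}\big).$$
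So $\bar\partial g=O_R(|n|^{-c})$ in $L^p(K_R)$ for some $p>2$.

Put $G=|n|^{-1}\log\psi_n^0$. The Cauchy transform shows that $G\circ\chi$ is uniformly within $O_R(|n|^{-c})$ of a holomorphic function on $\operatorname{int}K_R$. Since $|G'|\ge R^{-C}$ and $|G''|\le R^C$ near $\chi(K_R)$, local inversion of $G$ gives the same for $\chi$, provided $R$ is a small power of $|n|$.

Choose such an $R$, pass to the unit disc and dilate slightly. By Hölder continuity, $\chi$ is within $t=C|n|^{-c}$ of a function $F$ holomorphic on the closed disc. This $F$ has one zero, which stays away from the circle, and $\log|F|=O(t)$ on the circle. So on $|z|\le1-\sqrt t$ it is an automorphism of the disc multiplied by $e^{O(\sqrt t)}$. Since $\chi$ is Hölder and fixes three boundary points, $\omega(n)\le C|n|^{-c}$. ∎

**Lemma 6.3.** *Let $N=\lfloor|\log\varepsilon|^{1/3}\rfloor$ and $2\le R\le N^c$. Then $|A_1-A_2|+|B_1-B_2|\le R^CN^{-c}$ on $K_R$.*

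*Proof.* Near $[0,\infty]^2$, the difference of the two reflected Green functions is uniformly bounded and harmonic in each variable. Hence the kernel of $\tilde\Lambda^1-\tilde\Lambda^2$ extends, in local coordinates, to a bounded holomorphic function on a fixed neighbourhood of $[0,\infty]^2$. By Lemma 6.1 and the two constants theorem in each variable, it is $O(\varepsilon^c)$ on a smaller neighbourhood.

Let $\mathcal T:\mathcal V^1\to\mathcal V^2$ preserve the principal parts and the value at $z=2$. By (4.2) and Cauchy's inequalities,
$$\mathcal T\psi_n^1-\psi_n^1=O(\varepsilon^ce^{CN})\quad\text{near }[0,\infty],\qquad n\in T_N.$$
So the $3N$ Laurent coefficients of $\mathcal T\psi^1_n$ which must vanish for membership in $V_0(n)$ are $O(\varepsilon^ce^{CN})$.

Remove these coefficients one at a time, lowest order first at each point. At each step subtract a multiple of a function $\psi^2_m$, $m\in T_N$, having the order in question at that point and at least the orders of $\psi_n^0$ at the other two. By (4.2), each step multiplies the bound by at most $e^{CN}$. What remains is $(1+O(\varepsilon^ce^{CN^2}))\psi_n^2$. With our choice of $N$, and after decreasing $c$,
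$$\mathcal T\psi_n^1(z)=\psi_n^2(z)\big(1+O(\varepsilon^c)\big),\qquad z\in K_R,\ n\in T_N.$$

For all unimodular $\xi$ outside a set of length $O(1/N)$, we have $|\operatorname{Re}(\xi\psi_n^2(z))|\ge N^{-2}|\psi_n^2(z)|$ on $bT_N$. The functional $w(\psi)=\operatorname{Re}(\xi\,\mathcal T\psi(z))$ on $\mathcal V^1$ then has the boundary signs of $\operatorname{Re}(\xi\psi_n^2(z))$. By Lemmas 5.4, 5.3 and 6.2, it satisfies
$$w_{2,0}=A_1w_{0,0}+B_1w_{1,0}+O_R(N^{-c}).$$
It satisfies the same relation with $A_2,B_2$, by (5.1). Two almost orthogonal values of $\xi$ give the result. ∎

*Proof of Theorem 2.* Let $x\in X$ be at distance at least $t$ from $bX$, with $t$ small. Join $x$ to a fixed interior point by a path of length $O(\log(1/t))$ in the hyperbolic metric of $X$. This path lifts into $K_R$ with $R=t^{-C}$. On discs of radius $R^{-C}$ along the lift, $\sigma_j\circ\pi$ has $C^\alpha$ norm at most $R^C$. By Schauder's estimates, the functions $u_j,v_j,A_j,B_j$ of Proposition 5.2 have $C^{1,\alpha}$ norm at most $R^C$ there. Also $u_j\ge R^{-C}$.

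We claim that $|\nabla B_j|\ge R^{-C}$ on the halves of these discs. Drop $j$, fix $z_0$, and put
$$q=\psi_{2,0}-A(z_0)-B(z_0)\psi_{1,0}=\lambda\big(\chi-\chi(z_0)\big)\big(\chi-\overline{\chi(z_0)}\big),$$
where $C^{-1}\le\lambda\le C$. This function is injective on $\mathbb H$, and its maximum modulus on a disc of radius $R^{-C}$ about $z_0$ is at least $R^{-C'}$.

Rescale this disc so that the conductivity has bounded $C^\alpha$ norm, and normalize $q$. The resulting injective solutions lie in a family which is compact in $C^1_{loc}$. A homeomorphic solution of (1.1) with Hölder $\mu$ has positive Jacobian everywhere [ACFJK]. Hence $|\nabla q(z_0)|\ge R^{-C}$. Since $\nabla\operatorname{Im}q=u\nabla B$ at $z_0$, the claim follows.

Interpolation between Lemma 6.3 and the $C^{1,\alpha}$ bounds now gives $Z_1-Z_2=O_R(N^{-c})$. Since $v_j=\operatorname{Re}Z_j$, a second interpolation gives $\nabla(v_1-v_2)=O_R(N^{-c})$. By (0.5), $\log(\sigma_1/\sigma_2)$ has oscillation $O_R(N^{-c})$ along the path.

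Take for $t$ a small power of $1/N$, and use Hölder continuity near $bX$. We obtain $\sigma_1=\lambda_0\sigma_2(1+O(N^{-c}))$ on $X$, with a constant $\lambda_0$. Dirichlet's principle, applied to one fixed nonzero boundary value, gives $\lambda_0=1+O(N^{-c}+\varepsilon)$. Theorem 2 is proved. ∎
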